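\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dep}{\operatorname{dep}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Almost ballistic escape from Anderson localization]{Almost ballistic escape from Anderson localization for a quasi-periodic nonlinear Schr\"odinger equation on $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Anderson localization, discrete nonlinear Schr\"odinger equation, quasi-periodic potential, growth of moments, slow-fast systems, multi-scale analysis}

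\begin{abstract}
We show that an on-site pure power nonlinearity can turn Anderson localization into almost ballistic transport. For the almost Mathieu potential on a period two background, in the localized regime, and for every sufficiently high power, we construct a solution with rapidly decaying initial data whose whole mass is at distance at least $ct/\log^Ct$ at large times $t$. Its moments grow at the largest possible polynomial rate, whereas those of the linear equation grow at most logarithmically. The proof combines chaotic dynamics on two lattice sites with a multi-scale scheme that takes back the radiation emitted by the moving packet.
\end{abstract}
\maketitle

\section{Introduction and Main Result}

Let $W\ge2$, let $v=(v_n)_{n\in\Z}$ be a bounded real sequence, and put
\[
H=\Delta+V,\qquad (\Delta u)_n=u_{n-1}+u_{n+1},\qquad V_n=(-1)^nW+v_n .
\]
We study, for $p\in\N$, the equation
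\begin{equation}\label{NLS}
iu_t+Hu+|u|^{2p}u=0,\qquad u(t)\in\ell^2(\Z).
\end{equation}
Our main example is the quasi-periodic potential
\begin{equation}\label{QP}
V_n=W\cos\pi n+\lambda\cos2\pi(\theta+n\alpha).
\end{equation}
We assume that the linear flow is localized in the following sense: for some $A\ge1$,
\begin{equation}\label{UL}
|e^{itH}(n,m)|\le (W+|t|)^Ae^{-|n-m|/A}\qquad(n,m\in\Z,\ t\in\R).
\end{equation}
Linear solutions with rapidly decaying data then satisfy $\sum_n|n|^s|u_n(t)|^2\le C\log^s(2+|t|)$.

Shi and Wang \cite{SW} proved, for trigonometric potentials on $\Z^d$, that many localized solutions survive a power nonlinearity. Behind such results lies the question of whether linear localization restrains \emph{all} solutions with localized data, at least to the extent that their moments grow more slowly than any power of $t$. We answer it in the negative for \eqref{NLS}. Write $\|\cdot\|$ for the $\ell^2$ norm.

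\begin{thm}\label{main}
There is an absolute constant $\lambda_0>0$ with the following property. Let $A\ge1$, $W\ge W_0(A)$ and $p\ge p_0(A,W)$. Suppose that $\sup_n|v_n|\le\lambda_0$ and that \eqref{UL} holds. Then there are a solution $u$ of \eqref{NLS} with $\|u\|\le 3/2$, a nondecreasing function $X:[0,\infty)\to\N$ and constants $c,C>0$ such that
\[
|u_n(0)|\le Ce^{-c\log^2(2+|n|)}
\]
and, for all $t,L\ge0$,
\[
X(t)\ge \frac{ct}{\log^C(2+t)},\qquad |u_{X(t)}(t)|\ge\frac12,\qquad
\|u(t)1_{|n-X(t)|>L}\|\le Ce^{-cL}+Ce^{-c\log^2(2+t)} .
\]
\end{thm}

\begin{cor}\label{corQP}
Let $V$ be given by \eqref{QP} with $0<\lambda\le\lambda_0$. Let $\alpha$ be Diophantine, $W\ge W_0(\alpha,\lambda)$ and $p\ge p_0(W)$. For every $\theta$, the bound \eqref{UL} holds, and \eqref{NLS} has a solution with all moments finite and
\[
\sum_n|n|^s|u_n(t)|^2\ge \frac14\Big(\frac{ct}{\log^C(2+t)}\Big)^s\qquad\text{for all } s>0,\ t\ge0 .
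\]
Moreover, if $\lambda W$ exceeds an absolute constant, then for every $\theta$ and almost every $\alpha$ the operator $H$ has pure point spectrum with exponentially decaying eigenfunctions.
\end{cor}

\begin{rem}
The moment of order $s$ of any rapidly decaying solution is $O(t^s)$, so the power of $t$ is optimal.
\end{rem}

\begin{rem}
With $\varepsilon=1/W$, rescaling $t$ and $u$ turns \eqref{NLS} into
\[
iu_t+(\varepsilon\Delta+\cos\pi n+\varepsilon v_n)u+\delta|u|^{2p}u=0
\]
for any prescribed $\delta>0$. Negative $\delta$ is covered by the substitution $u_n\mapsto(-1)^n\bar u_{n+1}$. There is no conflict with perturbative stability theorems, in which $p$ is fixed before $\varepsilon$ and $\delta$.
\end{rem}

\begin{rem}
The proof needs both the high power and the period two background. It does not cover the cubic equation, the potentials of \cite{SW} without a background, or independent random potentials. The solution is a special one, and we claim nothing about typical data.
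\end{rem}

\subsection{Ideas of the proof}
For large $p$, a site with $|u_n|<1$ is almost linear, while a site with $|u_n|\approx1$ can rotate with frequency of order $p$. Two adjacent rotating sites form a fast Hamiltonian system whose parameters are the two neighbouring amplitudes. We show that this system has a horseshoe. By selecting an itinerary in the horseshoe we select the force that the pair exerts on the rest of the lattice. This way of steering slow variables is due to Gelfreich--Turaev \cite{GT} and Br\"annstr\"om--Gelfreich \cite{BG}.

The pair can also move. Along a suitable orbit of the fast system, the site $x$ stops rotating. The remaining fast site $x+1$ then couples $x$ to $x+2$. These two sites have nearly the same potential, so the mass passes from one to the other, and a new pair forms at $x+1,x+2$.

The main difficulty is radiation. Each step, and the chaotic motion itself, emits a definite amount of mass, and the supply of mass is finite. Here localization works in our favour. By \eqref{UL}, the radiation occupies only $O(R)$ frequencies up to an error $e^{-R}$, and the pair can take it back in time $R^C$. The pair keeps radiating while it does so, in a way that we cannot predict. We treat this as a game, and win it at all scales and for all times. The argument draws on noise shaping \cite{DD}, nested feedback \cite{Tee}, Blackwell's half-space condition \cite{Bla} and Spencer's balancing strategy \cite{Spe}.

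Waiting for a time $\log^C|x|$ at $x$ leaves a residue of size $e^{-\log^2|x|}$. We let the packet walk towards the origin from far away, reverse time and pass to a limit, as in Merle's construction \cite{Mer}. In this way no residue has to be followed for an infinite time.

\subsection{Earlier work on nonlinear localization}
The subject goes back to Fr\"ohlich--Spencer--Wayne \cite{FSW}. Localized solutions that are quasi-periodic in time were constructed for random potentials in \cite{BW08}, and for quasi-periodic potentials in \cite{GYZ,SW}. For general data there are stability results on long finite time intervals \cite{WZ,CSZ,CSW}, including the recent bound on the second moment in \cite{MSWZ}. For all times, Bourgain--Wang \cite{BW07} bounded the second moment by a small power of $t$ when the coefficient of the nonlinearity decays in space.

Simulations of the cubic random model show subdiffusive spreading \cite{PS,FKS}, and whether it lasts forever is debated; see \cite{FKrS}. Transfer of energy along lattices has been proved for pendula with specially designed couplings \cite{KLS,GG}. Infinite cascades have been constructed for the resonant cubic equation on the square torus \cite{Che}. We know of no earlier polynomial lower bound on spreading for a lattice Schr\"odinger equation with a localized linear part and an on-site power nonlinearity.

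\subsection{Structure of the paper}
Section \ref{lin} shows how to absorb radiation, and is the only place where \eqref{UL} is used. Section \ref{non} constructs the solution. Appendix \ref{appA} analyses the fast system, and Appendix \ref{appB} proves Corollary \ref{corQP}.

\section{Linear analysis}\label{lin}

In this section $T\ge1$ and $0<\eta<1/4$ are fixed, $W$ is large, and $\lambda_0+3/W\le\eta/T$. Constants may depend on $A,W,T,\eta$ unless we say otherwise. They never depend on the position $x$.

\subsection{The operator outside the packet}
Let $\Lambda_x=\Z\setminus[x-1,x+2]$. Its end points are $n_1=x-2$ and $n_2=x+3$. The \emph{depth} $\dep(n)$ is the distance from $n$ to $[x-1,x+2]$, and $\|z\|_{>y}$ is the norm of the part of $z$ at depth greater than $y$. Put $\sigma_1=(-1)^{x-1}$, $\sigma_2=(-1)^x$, $\sigma_{j+2}=-\sigma_j$, and
\[
K=K_x=H|_{\Lambda_x}-\sum_{j=1,2}\frac{\sigma_j}{2W}\langle\delta_{n_j},\cdot\rangle\delta_{n_j},\qquad U=e^{iTK}.
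\]
Since $\Delta$ anticommutes with $(-1)^n$, the spectrum of $K$ lies within $\eta/T$ of $\pm W$. The two spectral projections $\Pi_\pm$ are within $O(1/W)$ of the projections onto the even and the odd sites. Hence the four vectors
\[
b_j=i\Pi_{\sigma_j}\delta_{n_j},\qquad b_{j+2}=-\frac{i\sigma_j}{2W}\Pi_{-\sigma_j}\delta_{n_j}\qquad(j=1,2)
\]
have norm $O(1/W)$, with an absolute constant. A \emph{signal} is a summable sequence $d:\Z\to\C^4$. It produces the vector
\[
[d]=\sum_{k\in\Z}\sum_{j=1}^4d_{k,j}U^{-k}b_j .
\]
Thus $z_k=U^k(z+[d1_{<k}])$ is the state at time $kT$ of the linear system driven by $d$.

Fix a cutoff $\chi$ equal to $1$ on $[-1,1]$, supported in $[-2,2]$, with $|\chi^{(m)}|\le C^{m+1}m!^2$. Then
\begin{equation}\label{proj}
\Pi_\pm=\int\hat\chi(t)e^{it(K\mp W)}dt,\qquad|\hat\chi(t)|\le Ce^{-c\sqrt{|t|}} .
\end{equation}

\begin{lem}\label{annih}
There is $A'=A'(A)$ such that
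\begin{equation}\label{tail}
\|U^kb_j\|_{>y}\le(W+|k|)^{A'}e^{-y/A}.
\end{equation}
For each $R\in\N$ there is a set $Z_R$ of at most $2R$ points of the unit circle such that, if $Q(\zeta)=\sum Q_k\zeta^k$ vanishes on $Z_R$, then
\begin{equation}\label{kill}
\|[Q*d]\|\le\|d\|_1\,e^{-R/A}\sum_k|Q_k|(W+|k|)^{A'} .
\end{equation}
\end{lem}

\begin{proof}
Extend $K$ by zero to $\ell^2(\Z)$. The operator $K-H$ has norm $O(W)$ and range supported in $[x-2,x+3]$. Duhamel's formula and \eqref{UL} give $\|e^{itK}\delta_{n_j}\|_{>y}\le(W+|t|)^{C(A)}e^{-y/A}$. With \eqref{proj} and $T\le W$ this gives \eqref{tail}.

Let $K_R$ be the restriction of $K$ to depth at most $R$, let $U_R=e^{iTK_R}$, and let $Z_R$ be the spectrum of $U_R^{-1}$. Duhamel's formula again gives $\|(U^k-U_R^k)\delta_{n_j}\|\le(W+|k|)^{C(A)}e^{-R/A}$. Now use $Q(U_R^{-1})=0$, the identity $[Q*d]=Q(U^{-1})[d]$, and the fact that $\Pi_\pm$ commute with $U$.
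\end{proof}

For a $\C^4$-valued function $g$ analytic on $|\mu|\le1/T$, write $\{g\}=\sum_jg_j(K-\sigma_jW)b_j$.

\begin{lem}\label{interp}
If $|g|\le B_0$ on $|\mu|\le1/T$, then $\{g\}=[g(0)\delta_0+\mathsf c]$, where
\[
|\mathsf c_k|\le CB_0\eta^2e^{-c\sqrt{\eta|k|}}
\]
with absolute constants. The sum of these bounds over $k$ is at most $C'B_0\eta$.
\end{lem}

\begin{proof}
Expand $(g(\xi/T)-g(0))\chi(\xi/\eta)$ in a Fourier series on $[-\pi,\pi]$. Its $m$-th derivative is at most $B_0C^{m+1}m!^2\eta^{1-m}$, and its support has length at most $4\eta$. Optimizing in $m$ bounds the coefficients. Then substitute $\xi=T(K-\sigma_jW)$ on the range of $\Pi_{\sigma_j}$.
\end{proof}

\begin{defn}
A vector $z\in\ell^2(\Lambda_x)$ is \emph{$M$-tame} if for each $R\in\N$ there is a signal $d$, supported in $|k|\le MR^M$, with $\|d\|_1\le MR^M$ and $\|z-[d]\|\le e^{-R}$. A family of vectors is \emph{tame} if one $M$ serves for all its members.
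\end{defn}

Put $\|z\|_\sharp=\sum_n(5W)^{\dep(n)}|z_n|$. Let $\mathcal S:\ell^2(\Lambda_x)\to\ell^2(\Lambda_{x+1})$ be extension by zero followed by restriction.

\begin{lem}\label{tame}
\begin{itemize}
\item[(1)] If $z$ is $M$-tame, then $\|U^kz\|_{>y}\le C_M(1+|k|)^{A'}e^{-y/2A}$.
\item[(2)] If $|s|\le T+2$, then $e^{isK}z=\{g\}$, where $g$ is linear in $z$ and $|g|\le C\|z\|_\sharp$ with $C$ absolute. These vectors are tame when $\|z\|_\sharp$ is bounded.
\item[(3)] $\mathcal S$ maps tame families to tame families.
\end{itemize}
\end{lem}

\begin{proof}
For (1), take $R=\lceil y\rceil+1$ and use \eqref{tail}.

For (2), the three-term recursion writes $\delta_n$ as a polynomial in $K$ applied to $\delta_{n_j}$. On the unit discs about $\pm W$ this polynomial is bounded by $(2W+4)^{\dep(n)-1}$. Tameness follows from Lemma \ref{interp}.

For (3), the range of $\mathcal SK_x-K_{x+1}\mathcal S$ lies at depth at most $2$. So $\mathcal Se^{itK_x}\delta_{n_j}$ is a superposition, of total weight $C(1+|t|)$, of vectors $e^{isK_{x+1}}\delta_n$ with $|s|\le|t|$ and $\dep(n)\le2$. By (2), each of these is $e^{ikTK_{x+1}}$ applied to a tame vector, with $|k|\le|t|$. Apply this to $[d]$, with the integral \eqref{proj} cut off at a large power of $R$. All lengths and weights remain polynomial in $R$.
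\end{proof}

\subsection{Notch filters}
For $n$ points $\zeta_j$ of the unit circle and $0<\rho\le1/(2n)$, the \emph{notch filter} with these zeros and width $\rho$ is
\[
q(\zeta)=\prod_{j=1}^n\frac{1-\bar\zeta_j\zeta}{1-(1-\rho)\bar\zeta_j\zeta}=1+\sum_{k\ge1}q_k\zeta^k .
\]

\begin{lem}\label{notch}
We have $|q|\le e^{n\rho}$ on $|\zeta|\le1+\rho/2$. With absolute constants,
\[
\sum_{k\ge1}|q_k|\le C\sqrt n,\qquad |q_k|\le Cn\rho\log(1/\rho)\,e^{-\rho k/3}\quad(k\ge1).
\]
\end{lem}

\begin{proof}
Each factor maps the circle $|\zeta|=1+\rho/2$ to a circle symmetric about $\R$, whose two real points have modulus at most $1+\rho$. This proves the first claim. By Parseval's identity, $\sum_{k\ge1}|q_k|^2(1+\rho/2)^{2k}\le e^{2n\rho}-1$, and Cauchy--Schwarz gives the second. For the third, integrate $|q-1|\le C\sum_j\rho/|1-(1-\rho)\bar\zeta_j\zeta|$ over the same circle.
\end{proof}

\subsection{Absorbing a given vector}
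A weak signal can remove a tame vector in polylogarithmic time, without first making it appreciably larger.

\begin{prop}\label{absorb}
Given $M$ and $0<\kappa_2\le1$, there are $c,C>0$ such that the following holds.
\begin{itemize}
\item[(1)] Let $0<\varepsilon<c$, and let $z$ be within $\varepsilon$ of an $M$-tame vector. Suppose that at each time $k\ge0$ we are told $z$ up to an error $Me^{-k^{1/3}}$. Then we can choose $P_k\in\C^4$ at time $k$, with $|P_k|\le1$, so that $z_k=U^k(z+[P1_{<k}])$ satisfies
\begin{equation}\label{mono}
\min_{0\le s\le1}\|z_k-sU^kz\|\le\kappa_2,\qquad\|z_k\|_{>y}\le Ce^{-cy}+C\varepsilon .
\end{equation}
For $k\ge\log^C(1/\varepsilon)$ we have $P_k=0$ and $\|z_k\|\le C\varepsilon$.
\item[(2)] If $z$ is $M$-tame, there is a signal $P$ supported in $[-C,0)$, with $|P_k|\le1$, such that $\|[P]-z\|\le\kappa_2$ and each $[P1_{<k}]$ is within $\kappa_2$ of the segment from $0$ to $z$.
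\end{itemize}
\end{prop}

\begin{proof}
{\bf Step 1. The basic operation.}
Let $d$ be supported in $[-N,N]$ with $\|d\|_1\le N$, where $N\ge\max(W,R)$ is large. Let $D\ge3N$. Take the notch filter with zeros $\{\zeta^D:\zeta\in Z_R\}$ and width $\rho=N^{-A'-5}$, and set
\[
P^D_k=\sum_{1\le j\le\rho^{-2}}q_j\,d_{k-jD}.
\]
These copies of $d$ have disjoint supports in $[2D/3,2D\rho^{-2}]$, and each has $\ell^1$ norm at most $N^{-A'-1}$. By \eqref{kill} and Lemma \ref{notch},
\begin{equation}\label{basic}
\|[d]+[P^D]\|\le(DN)^Ce^{-R/A}.
\end{equation}
At an intermediate time $k$, the completed copies contribute to $U^k[P^D1_{<k}]$ a vector of norm at most $C\sqrt R\,\|[d]\|$. By \eqref{tail}, the unfinished copy contributes a vector with $\|\cdot\|_{>y}\le CN^{-1}e^{-y/A}$ for all $y\ge0$.

{\bf Step 2. The first stage.}
We may assume $M\ge3$. Take $R=R_0$ large and $N=MR^M$, and wait until time $R^3$. Among the signals allowed in Step 1, choose the one for which $[d]$ is closest to our estimate of $z$. Then $\|[d]-z\|\le Ce^{-R}+\varepsilon$. Use the signal
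\[
\frac1n\sum_{j=1}^nP^{D_j},\qquad n=\lceil R^{2/3}\rceil,\quad D_j=3N\lceil4\rho^{-2}\rceil^{j-1}.
\]
The $n$ parts are used one after another, and they end before $k_1=\lceil\exp R^{3/4}\rceil$. By \eqref{basic}, each completed part removes $[d]/n$ up to an error $e^{-R/2A}/n$. The part in progress contributes $O(R^{-1/6})$. So \eqref{mono} holds up to time $k_1$, and $\|z_{k_1}\|\le Ce^{-R_0/2A}+\varepsilon$.

Replacing $D_j$ by $-D_j$ and changing the sign of the signal proves (2).

{\bf Step 3. The later stages.}
At time $k_m$, $m\ge1$, put $R_m=\lfloor k_m^{1/3}\rfloor$. As above, choose a signal of size $MR_m^M$ that produces $z$ up to $Ce^{-R_m}+\varepsilon$. Add $P1_{<k_m}$ to it, and apply Step 1 to the sum with $R=R_m$, $N=k_m^{C}$ and $D=3N$. This stage ends by time $k_{m+1}=k_m^{C'}$, and then $\|z_{k_{m+1}}\|\le Ce^{-R_m/2A}+\varepsilon$. Stop after the first stage with $e^{-R_m/2A}\le\varepsilon$. This happens before time $\log^C(1/\varepsilon)$.

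During stage $m$, apart from the unfinished copy, $z_k$ has norm at most $C\sqrt{R_m}\,e^{-R_{m-1}/2A}$. By \eqref{tail} and Lemma \ref{tame}(1), the same vector has $\|\cdot\|_{>y}\le k_m^Ce^{-y/2A}+\varepsilon$. If $R_0$ is large, $k_m^Ce^{-R_{m-1}/2A}$ is small uniformly in $m\ge1$. The first bound, and the geometric mean of the two, give \eqref{mono}.
\end{proof}

\subsection{Absorbing persistent noise}
Fix $B\ge1$ and $c_0>0$, and consider the following game. At time $k=0,1,\dots$ we choose a unit vector $\ell_k\in\C^4$. An opponent answers with $f_k\in\C^4$ such that
\begin{equation}\label{rule}
|f_k|\le B,\qquad\re\langle\ell_k,f_k\rangle\le-1 .
\end{equation}
At time $k$ we know each earlier $f_l$ only up to an error $Be^{-c_0\sqrt{k-l}}$.

\begin{prop}\label{game}
For a game of any finite length there is a strategy for which the vectors $z_k=U^k[f1_{[0,k)}]$ are $M$-tame and satisfy $\|z_k\|\le C(\log W)^C/W$. Neither $M$ nor $C$ depends on the length, and $C$ does not depend on $W$.
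\end{prop}

We use the following form of the balancing strategy of \cite{Spe}.

\begin{lem}\label{hedge}
Suppose that in each of at most $L$ rounds we can force any one real linear functional of the outcome to be nonpositive. Let $S_1,\dots,S_n$ be running sums of prescribed linear functionals of the outcomes, with increments of size at most $D$. Suppose that before each round we know every $S_a$ up to an error $D$. Then we can keep $|S_a|\le CD\sqrt L\log(2n)$ throughout.
\end{lem}

\begin{proof}
Let $\tau=1/(D\sqrt L)$, and let $\tilde S_a$ be the estimates. Force $\sum_a\sinh(\tau\tilde S_a)\Delta S_a\le0$, where $\Delta S_a$ is the next increment. By Taylor's formula, $\sum_a\cosh\tau S_a$ grows by a factor at most $1+C/L$ in each round.
\end{proof}

\begin{proof}[Proof of Proposition \ref{game}]
{\bf Step 1. The scales.}
Let $R_1$ be a large integer depending on $B,c_0$. Put $L_0=1$, $L_m=R_m^{100}$ and $R_{m+1}=L_m$ for $m\ge1$. Let $q^m$ be the notch filter with zeros $Z_{R_m}$ and width $\rho_m=L_m^{-0.9}$. By Lemma \ref{notch},
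\begin{equation}\label{taps}
|q^m_k|\le L_m^{-0.85}e^{-\rho_mk/3}\qquad(k\ge1).
\end{equation}
Define sequences on $k\ge0$ by $f^0=f$ and $f^{m-1}=q^m*f^m$. Then $f=Q^m*f^m$, where $Q^m=q^1\cdots q^m$ and $Q^0=1$.

On $|\zeta|=1-1/(k+1)$ we have
\[
\log|1/Q^m|\le\sum_j2R_j\log\big(1+\rho_j(k+1)\big)\le C(k+1)^{1/4}.
\]
So the $k$-th coefficient of $1/Q^m$ is at most $Ce^{Ck^{1/4}}$. Consequently we always know the past of $f^m$ up to an error of $\ell^1$ norm $C(B,c_0)$, uniformly in $m$ and $R_1$.

{\bf Step 2. Induction on scales.}
An \emph{$m$-epoch} is a time interval $[jL_m,(j+1)L_m)$. We claim that there is a procedure of level $m$ which does the following. At the start of each $m$-epoch it accepts an arbitrary sequence $\ell$ of vectors in $\C^4$ indexed by that epoch. It guarantees
\begin{equation}\label{level}
\re\sum_{k\in\text{epoch}}\langle\ell_k,f^m_k\rangle\le-c_m\|\ell\|_\infty,\qquad
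\|f^j-f^{j-1}\|_\infty\le L_j^{-1/5}\quad(1\le j\le m),
\end{equation}
where $c_m=1-\sum_{1\le j\le m}L_j^{-0.19}\ge1/2$. In particular $|f^m_k|\le2B$. Level $0$ is \eqref{rule}.

Assume level $m-1$ and write $L=L_m$. Split each $m$-epoch into $(m-1)$-epochs, which we call rounds. They have length at most $L^{0.01}$. Put $s=f^{m-1}-f^m=(q^m-1)*f^m$. As long as $|s|\le L^{-1/5}$, the procedure of level $m-1$ gives the first inequality of \eqref{level} for $f^m$ on any single round, with any input. Since $s_t$ depends only on times before $t$, we may prove the bound on $s$ by induction on time.

Mark the $L^{0.6}$ rounds on which $\sup|\ell_k|$ is largest, and let $\tau$ be the smallest of these suprema. On a marked round, use $\ell$ itself as the input. On the unmarked rounds, apply Lemma \ref{hedge} to the following sums over unmarked times $k$ of the epoch:
\begin{itemize}
\item the real coordinates of $L^{0.85}\sum_{k<t}q^m_{t-k}f^m_k$, for each $t$ in this epoch or the next;
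\item $\tau^{-1}\re\sum_k\langle\ell_k,f_k^m\rangle$, if $\tau>0$.
\end{itemize}
Here $D=CL^{0.01}$, so all these sums stay below $L^{0.52}$.

By \eqref{taps}, the current and the previous epoch contribute at most $CL^{-0.85}(L^{0.52}+L^{0.61})$ to $s_t$. Older epochs contribute at most $CLe^{-L^{0.1}/3}$. Hence $|s_t|\le L^{-1/5}$. The pairing with $\ell$ over the epoch is at most
\[
-c_m\big(\|\ell\|_\infty+(L^{0.6}-1)\tau\big)+L^{0.52}\tau\le-c_m\|\ell\|_\infty .
\]
This proves the claim.

Our strategy is the procedure of level $m$ with input $0$, where $L_m$ exceeds the length of the game. For $j>m$, the second bound in \eqref{level} then follows directly from \eqref{taps}. So $|f^j_k|\le2B$ for all $j$.

{\bf Step 3. The state.}
Fix $k$ and put $\bar f^m=f^m1_{[0,k)}$. The signal $\bar f^{m-1}-q^m*\bar f^m$ vanishes before time $k$. At time $k+l$ it is at most $2B\sum_{j>l}|q^m_j|$. Let
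\[
d^m=Q^{m-1}*(\bar f^{m-1}-q^m*\bar f^m).
\]
Lemma \ref{notch} gives $|Q^m_l|\le Ce^{-\rho_ml/3}$, and so $|d^m_{k+l}|\le CL_me^{-l/L_m}$ for $l\ge0$. The sum of the $d^m$ telescopes, and $[Q^m*\bar f^m]\to0$ by \eqref{kill}. Therefore $z_k=\sum_{m\ge1}U^k[d^m]$, where
\[
\|[d^m]\|\le CL_m^2/W,\qquad\|[d^m]\|\le(WL_m)^Ce^{-R_{m-1}/A}\quad(m\ge2).
\]
Recall that $L_m=R_{m-1}^{10^4}$. Using the first bound when $m=1$ or $R_{m-1}\le C\log W$, and the second otherwise, bounds $\|z_k\|$. For tameness, keep the terms with $m=1$ or $R_{m-1}\le C_WR$, and cut their signals off at a power of $R$.
\end{proof}

\section{Nonlinear Analysis}\label{non}

\subsection{The slow-fast decomposition}
Suppose that the sites $x$ and $x+1$ have modulus close to $1$. For $j=1,2$ put
\[
\phi_j=\arg u_{x+j-1},\qquad e_j=e^{y_j}=\frac{|u_{x+j-1}|^{2p+2}}{p+1}.
\]
Let $w$ be the restriction of $u$ to all other sites. It consists of $h=(h_1,h_2)=(u_{x-1},u_{x+2})$ and $z=u|_{\Lambda_x}$. A dot denotes $d/dt$, and a prime denotes $d/d\tau$, where $\tau=(p+1)t$.

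For bounded $y$ we have $|u_{x+j-1}|=1+O(p^{-1}\log p)$. If also $\|w\|\le1/2$, then \eqref{NLS} is within $O_W(p^{-1}\log p)$, in $C^2$, of the \emph{frozen system}
\begin{equation}\label{frozen}
\begin{gathered}
\phi_j'=e_j,\qquad y_j'=-\partial_{\phi_j}E,\qquad w'=0,\\
E=e_1+e_2+2\cos(\phi_1-\phi_2)+2\re(\bar h_1e^{i\phi_1}+\bar h_2e^{i\phi_2}).
\end{gathered}
\end{equation}
For a family $\gamma^l(E,h)$ of periodic orbits of \eqref{frozen}, let $\mathcal T^l$ be the period, $J^l=\oint y\cdot d\phi$ the action, and $F^l_j$ the time average of $e^{i\phi_j}$. The first variation of the action, and the periodicity of $y_1+y_2$, give
\begin{equation}\label{dJ}
dJ^l=\mathcal T^l\Big(dE-2\re\sum_j\bar F^l_j\,dh_j\Big),\qquad\im\sum_j\bar F_j^lh_j=0 .
\end{equation}
The next proposition is proved in Appendix \ref{appA}. Hyperbolicity and transversality are meant within a level set of $(E,h)$.

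\begin{prop}\label{fast}
There is $\kappa_1>0$ such that, for all small $r>0$, the frozen system has a smooth family of hyperbolic periodic orbits $\gamma^0$ over the region
\[
|h_1|,|h_2|\le1.1r,\qquad|J-J_*|\le2\kappa_1 .
\]
Here $J=J^0$, and $J_*$ is its value at $h=(0,r)$, $E=E_*:=2+2.9r$. Over the part of the region where $|h_1+h_2|\ge r/2$ there are two more such families $\gamma^1,\gamma^2$, each joined to $\gamma^0$ in both directions by transverse heteroclinic orbits. Moreover:
\begin{itemize}
\item[(1)] Under $h\mapsto e^{i\vartheta}h$ and $h\mapsto\bar h$, the action $J^l$ is invariant and $F^l$ transforms like $h$.
\item[(2)] If $h_1,h_2>0$, the vectors $F^1-F^0$ and $F^2-F^0$ form a basis of $\R^2$.
\item[(3)] If $h_1h_2\ne0$ and $\arg(h_1/h_2)=\pm\pi/2$, then $\im\big(\overline{(F^l_1-F^0_1)}h_1\big)\ne0$ for some $l$.
\item[(4)] At $h=(0,r)$, $E=E_*$, an open family of orbits in $W^u(\gamma^0)$ satisfies $e_1\to0$ and $\phi_1\to\varphi$ as $\tau\to\infty$. The limit $\varphi$ is a smooth coordinate on this family, and $\sin\varphi\le-1/4$.
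\end{itemize}
\end{prop}

The constants of the construction are chosen in the following order.
\begin{itemize}
\item First $r$, then $r_1$ (Lemma \ref{step}), then $T$ and $B_0$ (Lemma \ref{park}).
\item Then $\eta$, so small that the sum in Lemma \ref{interp} is at most $1$ for functions bounded by $2B_0$. Then $\kappa_2\ll r_1^2$, and then $\lambda_0$. All of these are absolute constants.
\item Given $A$, we take $W$ large. This determines the constants of Theorem \ref{ind}.
\item Finally we take the leaf size $\kappa$ below small, and then $p$ large.
\end{itemize}
In this section $o(1)$ refers to the last two choices. It is uniform in $x$ and $w$.

\subsection{Leaves}
On a section transverse to $\gamma^l$, choose coordinates $(\xi^u,\xi^s)$ whose axes are the local unstable and stable manifolds. They depend smoothly on $(E,h)$, in finitely many charts. The frozen return map, or a fixed power of it, preserves $(E,t,w)$ and has the form
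\[
(\xi^u,\xi^s)\mapsto\big(\xi^u(\Lambda+O(|\xi|)),\ \xi^s(\Lambda^{-1}+O(|\xi|))\big),\qquad|\Lambda|\ge4 .
\]
Fix a small $\xi_0>0$. A \emph{leaf} of $\gamma^l$ is a $C^1$ graph $\xi^u\mapsto(\xi^s,E,t,w)$ over $[-\xi_0,\xi_0]$, with $|\xi^s|\le\kappa^2$ and derivative of norm at most $\kappa$. Each point of a leaf determines a solution of \eqref{NLS}. The leaf is \emph{at time $t_0$} if $t_0\le t\le t_0+o(1)$ on it.

The frozen map improves the defining inequalities of a leaf strictly, and the true return map converges to it in $C^1$. This gives the first of the following two facts. The second follows from the inclination lemma for the frozen system, applied over a bounded fast time.
\begin{itemize}
\item[(L1)] Every leaf contains an arc that the true return map stretches onto a leaf, expanding $\xi^u$ by a factor at least $2$.
\item[(L2)] Fix a curve, with $(E,t,w)$ constant, that crosses $W^s(\gamma^l)$ transversely. Every curve sufficiently $C^1$-close to it contains an arc that evolves into a leaf of $\gamma^l$, in a fast time independent of $p$.
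\end{itemize}
By (L2) we can pass between leaves of $\gamma^0$ and leaves of $\gamma^1,\gamma^2$, again with expansion at least $2$.

A \emph{schedule} is a piecewise constant function $l(t)\in\{0,1,2\}$. It defines the averaged system
\begin{equation}\label{avg}
\dot w=i\big(H|_{\Z\setminus\{x,x+1\}}w+F_1^l\delta_{x-1}+F_2^l\delta_{x+2}\big),\qquad\dot E=2\re\sum_j\bar F^l_j\dot h_j .
\end{equation}
By \eqref{dJ}, $J^l$ is constant while $l$ is constant. The next lemma is a version of the shadowing theorem of \cite{BG}.

\begin{lem}\label{shadow}
Start \eqref{avg} at the midpoint of a leaf. Use a schedule whose duration and number of jumps are bounded independently of $\kappa,p$, and suppose that the solution stays in the regions where the $\gamma^{l(t)}$ are defined. Then an arc of the leaf follows this solution up to $o(1)$ and ends as a leaf.

After any number of such operations, two solutions on the resulting leaf at time $t$ satisfy
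\begin{equation}\label{past}
\|w(s)-\tilde w(s)\|\le o(1)\,e^{-(t-s)}
\end{equation}
for all earlier times $s$ since the first operation.
\end{lem}

\begin{proof}
Use (L1) between the jumps and (L2) at the jumps. A point that stays on leaves for $n$ further returns has $|\xi^u|\le2^{-n}+o(1)$. So all but a fraction $o(1)$ of the returns are $o(1)$-close to $\gamma^l$, and on each of these the mean of $u_{x+j-1}$ is $F^l_j+o(1)$. The nonlinearity acting on $w$ is exponentially small in $p$.

The sum of the terms of the Hamiltonian of \eqref{NLS} that involve the sites $x,x+1$ equals $E+V_x+V_{x+1}+o(1)$. Its derivative is exactly $2\re\sum_j\bar u_{x+j-1}\dot h_j$. The term $iu_{x+j-1}$ of $\dot h_j$ does not contribute to this, just as $iF_j^l$ does not contribute in \eqref{avg}. Hence the increments of $(w,E)$ per return are those of \eqref{avg}, and Gronwall's inequality gives the first claim.

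Going backward, the distance between two points of a leaf is halved at each return or jump, and there are at least $cp$ of these per unit time. This gives \eqref{past}.
\end{proof}

\subsection{Moving by one site}

\begin{lem}\label{step}
There is $0<r_1<\min(r/10,\kappa_1)$ such that the following holds for small $\lambda_0$ and $1/W$. Consider a leaf of $\gamma^0$ at position $x$ on which $\|w\|\le1/4$ and
\[
|u_{x-1}|,\quad|u_{x+3}|,\quad\big||u_{x+2}|-r\big|,\quad|J-J_*|\ \le\ 2r_1 .
\]
It contains an arc that evolves, in time at most $2$, into a leaf of $\gamma^0$ at position $x+1$ with $|J-J_*|\le\kappa_1$. Meanwhile $|u_{x+1}|=1+o(1)$, and $|u_n|$ changes by $O(1/W)+o(1)$ for $n\notin[x,x+2]$.
\end{lem}

\begin{proof}
Take $x=0$. In this proof, $\phi_n,e_n,y_n$ are indexed by lattice sites.

{\bf Step 1. One fast site.}
Suppose that only site $1$ is fast, and put $\mathsf s=u_0+u_2$. Its frozen motion is $\phi_1'=E-2\re(\bar{\mathsf s}e^{i\phi_1})$, with $E>2|\mathsf s|$. Write $E=m+|\mathsf s|^2/m$ with $m>|\mathsf s|$. The invariant density of $\phi_1$ is a Poisson kernel. So the frequency is $\omega=\sqrt{E^2-4|\mathsf s|^2}$, and the mean of $e^{i\phi_1}$ is $\mathsf s/m$. As in \eqref{avg}, the averaged system is
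\begin{equation}\label{mon}
\dot u=iH|_{\Z\setminus\{1\}}u+i\frac{\mathsf s}m(\delta_0+\delta_2),\qquad\dot m=0 .
\end{equation}
In the variables $e^{-i(-1)^nWt}u_n$, the hopping terms oscillate with frequency $2W$. Integrating by parts, we see that the flow, and its derivative with respect to the data and $m$, are within $O(\lambda_0+1/W)$ of those of
\[
\dot u_0=\dot u_2=i\mathsf s/m,\qquad\dot u_n=0\quad(n\ne0,2).
\]
The moduli of the other sites change by $O(1/W)$.

Solve this last system with $u_0=e^{i\varphi}$, $u_2=r$, $E=E_*$, and $\varphi$ as in Proposition \ref{fast}(4). The difference $\mathsf d=u_0-u_2$ is constant, and $\mathsf s$ rotates at rate $2/m$. Thus
\[
|u_0|^2,\ |u_2|^2=\tfrac14(|\mathsf s|^2+|\mathsf d|^2)\pm\tfrac12|\mathsf s\mathsf d|\cos(2t/m+\varsigma),\qquad\tan\varsigma=\frac{-2r\sin\varphi}{1-r^2}>0 .
\]
So $|u_0|$ decreases and $|u_2|$ increases, both at a nonzero rate, until $|u_2|=1$ at $t_*=m(\pi/2-\varsigma)$. At that time $(u_0,u_2)=(r,e^{-i\varphi})$ up to a common phase. This is the conjugated mirror image of the initial state.

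The accumulated fast phase is $p\,\Theta(t)$ to leading order, where $\Theta(t)=\int_0^t\omega$. We have
\[
\Theta(t_*)=\pi\sqrt{r(2.9-2\cos\varphi)}+O(r)\quad\text{in }C^1\text{ with respect to }\varphi .
\]
For small $r$ its derivative does not vanish. Therefore, near the arrival,
\begin{equation}\label{twist}
\partial_\varphi|u_2|^2\ne0\quad\text{at fixed }\Theta .
\end{equation}
In \eqref{mon}, the time derivatives of $|u_0|^2$ and $|u_2|^2$ have extra terms of size $O(|u_{-1}|+|u_3|)$. So all these conclusions persist for \eqref{mon}, up to small errors, when $r_1,\lambda_0,1/W$ are small.

{\bf Step 2. The true return map.}
Use $\phi_1$ as time and consider the map over one turn. Let $\Xi=(E,t,(u_n)_{n\ne1})$, where now $E=e_1+2\re(\bar{\mathsf s}u_1)+V_1(|u_1|^2-1)$. While $e_0,e_2\le p^{-3}$, this map is
\[
\Xi\mapsto\Xi+2\pi p^{-1}\big(\mathcal V(\Xi)+o(1)\big)\quad\text{in }C^1,
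\]
where $\mathcal V$ is the vector field \eqref{mon} in the time $\Theta$. So its iterates of order $O(p)$ converge in $C^1$ to the flow of $\mathcal V$.

Near the departure, treat $e=e^y=e_0$ as an additional independent variable. Near the arrival, do the same with $e_2$. The frozen map fixes $\{e=0\}$ pointwise. By Step 1 it decreases $y$ by at least some $c>0$ at the departure, and increases $y$ by at least $c$ at the arrival, provided $e\le e^{-L}$ with $L$ a large constant.

Let $\tilde\Xi=\Xi+O(e)$ be the limit of $\Xi$ under forward, respectively backward, frozen iteration. The limit converges geometrically with all derivatives, and $\tilde\Xi$ is invariant under the frozen map. One true turn therefore changes $\tilde\Xi$ by $O(1/p)+o(1)e^y$. Along any curve, it changes the tangent vector by amounts satisfying
\begin{equation}\label{var}
|\Delta\partial\tilde\Xi|\le\frac Cp|\partial\tilde\Xi|+o(1)e^y(|\partial\tilde\Xi|+|\partial y|),\qquad
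|\Delta\partial y|\le C|\partial\tilde\Xi|+Ce^y|\partial y| .
\end{equation}

{\bf Step 3. Departure and transfer.}
The family in Proposition \ref{fast}(4) persists under the small change of $(E,h)$. An arc of our leaf follows it for a bounded fast time, until $e_0\le e^{-L}$. Parametrize this arc by $\varphi$. After $n\le\sqrt p$ further turns we have $e_0\le e^{-cn}$, and \eqref{var} gives $|\partial\tilde\Xi|\le C$ and $|\partial y|\le C(1+n)$. So over these turns $\tilde\Xi$ changes by $o(1)$ in $C^1$. From then on $e_0\le p^{-3}$, and the arc follows the flow of $\mathcal V$ in $C^1$ as long as $e_2\le p^{-3}$.

{\bf Step 4. Arrival.}
Stop at the first turn at which the midpoint of the arc has $y_2\ge-5\log p$. Since $y_2=(p+1)\log|u_2|^2-\log(p+1)$, \eqref{twist} gives $|\partial_\varphi y_2|\asymp p$. So a short subarc is a graph over a $y_2$-interval of length $\log p$ on which $e_2\le p^{-3}$, and it has slope $|\partial\tilde\Xi|\le C/p$.

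Iterate $O(\log p)$ more times, keeping the part where $y_2\le-L$. By induction from \eqref{var},
\[
|\partial\tilde\Xi|\le C/p+o(1)e^{y_2},\qquad 1/2\le\partial y_2\le2 .
\]
We obtain a curve that is $o(1)$-close in $C^1$ to a fundamental domain of a frozen fibre $\{\tilde\Xi=\text{const}\}$.

This fibre consists of the orbits of the frozen system at position $1$ along which $e_2\to0$ and $\phi_2$ tends to a given angle as $\tau\to-\infty$. By Step 1, the parameters and the angle are close to the conjugated mirror images of those in Proposition \ref{fast}(4). Time reversal and exchange of the two sites show that this angle is a coordinate on a family of orbits in $W^s(\gamma^0)$. So the fibre crosses $W^s(\gamma^0)$ transversely, and (L2) completes the proof.
\end{proof}

\subsection{Steering the radiation}
While the pair stays at $x,x+1$, the outer field solves
\begin{equation}\label{outer}
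\dot z=iKz+i\sum_j\tilde h_j\delta_{n_j}+i|z|^{2p}z,\qquad\tilde h_j=h_j+\frac{\sigma_j}{2W}z_{n_j}.
\end{equation}
Over a time interval $[0,T]$, the boundary terms add $U\{g\}$ to $z(T)$, where for $j=1,2$
\[
g_j(\mu)=\int_0^Te^{-i(\sigma_jW+\mu)t}\tilde h_j\,dt,\qquad
g_{j+2}(\mu)=-2\sigma_jW\int_0^Te^{-i(-\sigma_jW+\mu)t}\tilde h_j\,dt .
\]
We call $g$ the \emph{output} of the interval.

\begin{lem}\label{park}
There are $T,B_0\ge1$, depending only on $r,r_1$, such that the following holds for small $\lambda_0$ and $1/W$. Consider a leaf of $\gamma^0$ at time $0$ on which
\begin{equation}\label{range}
\|w\|\le\tfrac14,\quad|J-J_*|\le\kappa_1,\quad\tfrac12r_1\le|h_j|\le1.05r,\quad\max_j|h_j|\ge0.9r .
\end{equation}
For each unit vector $\ell\in\C^4$, it contains an arc that evolves into a leaf of $\gamma^0$ at time $T$ with $|J-J_*|\le r_1$, and on which
\[
\re\langle\ell,g(0)\rangle\le-4,\qquad|g(\mu)|\le B_0\quad(|\mu|\le1/T).
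\]
\end{lem}

\begin{proof}
By Lemma \ref{shadow} it suffices to find a schedule for \eqref{avg}, with room to spare in the inequalities. The correction in $\tilde h_j$ cancels the term $iz_{n_j}$ in $\dot h_j$:
\[
\dot{\tilde h}_j=i\sigma_jW\tilde h_j+iF_j^l+O(\lambda_0+1/W).
\]
Integration by parts gives $|g|\le B_0(T)$ and
\begin{equation}\label{cross}
g_{j+2}(0)=\int_0^Te^{i\sigma_jWt}F^l_j\,dt+O\big(1+T\lambda_0+T/W\big).
\end{equation}

{\bf Step 1. Beats.}
Write $h_j=a_je^{i(\sigma_jWt+\vartheta_j)}$. The angle $\beta=\arg(h_1/h_2)$ turns at speed $2W+O(1)$. Call one passage of $\beta$ through $[-\pi,\pi]$ a beat. In a beat of \emph{type} $l\in\{0,1,2\}$ we use $\gamma^l$ while $|\beta|\le\beta_0$ and $\gamma^0$ otherwise. Here $\beta_0$ is small and fixed.

The action $J^l$ is even in $\beta$, and the $a_j$ change by $O(1/W)$ during a beat. So a beat changes $J$ by $O(1/W)$. We cancel this change as follows. While $\gamma^l$ is in use, \eqref{dJ} gives
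\[
\dot J=-4\sigma_1W\mathcal T^0\im\big(\overline{(F_1^l-F_1^0)}h_1\big)+O(1).
\]
By Proposition \ref{fast}(1),(3), for a suitable $l$ the leading term is nonzero and has opposite signs at $\beta=\pm\pi/2$. An extra window at one of these angles, of $\beta$-length $O(1/W)$, restores $J=J_*$. A bounded number of beats with short windows of the same kind removes the initial error in $J$.

{\bf Step 2. Averaging over beats.}
For a beat of type $l$, with $a_1,a_2$ held fixed, define
\[
a_j\Omega_j^l=\frac1{2\pi}\int_{-\pi}^\pi F_je^{-i\arg h_j}d\beta,\qquad
C_j^l=\frac1{2\pi}\int_{-\pi}^\pi F_je^{-i\arg h_{3-j}}d\beta,
\]
where $F$ is the force in use at the angle $\beta$. These numbers are real by Proposition \ref{fast}(1). Both $a_j(\Omega^l_j-\Omega^0_j)$ and $C_j^l-C_j^0$ equal
\[
\frac{\beta_0}\pi(F^l_j-F^0_j)\big|_{h=(a_1,a_2)}+O(\beta_0^2).
\]
By Proposition \ref{fast}(2), the points $\Omega^0,\Omega^1,\Omega^2$ span a nondegenerate triangle. The affine function $C(\Omega)$ with $C(\Omega^l)=C^l$ satisfies $\partial C_j/\partial\Omega_j\ne0$.

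A beat of type $l$ multiplies $a_je^{i\vartheta_j}$ by $1+\frac\pi W(i\Omega_j^l+O(\lambda_0+1/W))$, because the forcing by $z_{n_j}$ oscillates. Alternate the three types in suitable proportions. In the limit $\lambda_0,1/W\to0$, this realizes any smooth path $\vartheta(t)$ with $\dot\vartheta$ in the triangle, while the $a_j$ stay constant. By \eqref{cross}, the limiting outputs are
\begin{equation}\label{outs}
g_j(0)=\int_0^Ta_je^{i\vartheta_j}dt,\qquad g_{j+2}(0)=\int_0^TC_j(\dot\vartheta)e^{i\vartheta_{3-j}}dt+O(1).
\end{equation}

{\bf Step 3. Choice of the path.}
Take $(\omega_1,\omega_2)$ inside the triangle with $\omega_1\omega_2\ne0$ and $\omega_1\ne\pm\omega_2$. For small $s>0$ and $(\mathsf a_{jm})\in\C^4$, let
\[
\vartheta_j(t)=\vartheta_j(0)+\omega_jt+2s\re\sum_{m=1,2}\mathsf a_{jm}(e^{-i\omega_mt}-1).
\]
To first order in $s$, the integrands of $g_m(0)$ and $g_{j+2}(0)$, where $j=3-m$, have time averages
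\[
is\,a_me^{i\vartheta_m(0)}\mathsf a_{mm}\qquad\text{and}\qquad
se^{i\vartheta_m(0)}\Big(-i\omega_m\frac{\partial C_j}{\partial\Omega_j}\mathsf a_{jm}+\text{const}\cdot\mathsf a_{mm}\Big).
\]
This linear map of $\mathsf a$ is triangular and invertible. Choose $\mathsf a$ so that its value is $-s\ell$. Then $\re\langle\ell,g(0)\rangle\le-sT+Cs^2T+C$. By compactness, $C$ is uniform in $\ell$, $a_j$ and $\vartheta(0)$. Fix $s$ small and then $T$ large.
\end{proof}

\subsection{The Inductive Theorem}
Put $\varepsilon_x=e^{-\log^2|x|}$. A leaf of $\gamma^0$ at position $x<0$ and time $t_x$ is \emph{admissible} if all its solutions satisfy the following conditions.
\begin{itemize}
\item[{\bf(Hi)}] The mass $\|u\|^2$ is within $1/W$ of $2+2r^2$, and the conserved energy
\[
\langle u,Hu\rangle+\frac1{p+1}\sum_n|u_n|^{2p+2}
\]
is at most $10$ in absolute value.
\item[{\bf(Hii)}] $|J-J_*|\le\kappa_1$, $|h_1|\ge0.99r$ and $|h_2|\ge0.9r_1$.
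\item[{\bf(Hiii)}] $z(t_x)-\mathfrak r$ is within $\varepsilon_x^2$ of an $M$-tame vector. Here $\mathfrak r$ is the same for the whole leaf, and $\|\mathfrak r\|\le C_1\sum_{x'<x}\varepsilon_{x'}^2$.
\end{itemize}

\begin{thm}\label{ind}
There are $M,C_1,c,C,x_0$ such that the following holds for large $p$ and all $x\le-x_0$. Every admissible leaf at $x$ contains an arc that evolves into an admissible leaf at $x+1$, with
\[
1\le t_{x+1}-t_x\le\log^C|x| .
\]
On this arc, for $t_x\le t\le t_{x+1}$ and $L\ge0$,
\begin{equation}\label{packet}
|u_{x+1}(t)|\ge\tfrac12,\qquad\|u(t)1_{|n-x|>L}\|\le Ce^{-cL}+C\varepsilon_x .
\end{equation}
\end{thm}

\subsection{Proof of the Inductive Theorem}
Set $t_x=0$ and $\varepsilon=\varepsilon_x$. For large $x_0$ we have $\|\mathfrak r\|\le\varepsilon$. We first record two consequences of the conservation laws.

On a leaf, the energy equals $W$ times the difference between the masses on the even and the odd sites, up to $O(1)$. By (Hi), each of these two masses is $1+r^2+O(1/W)$. Hence $\|w\|\le1/4$ and
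\begin{equation}\label{budget}
|h_j|^2+\|\Pi_{\sigma_j}z\|^2=r^2+O(1/W).
\end{equation}
Next, for bounded weights $\varpi_n(t)\ge0$ and any solution,
\begin{equation}\label{flux}
\frac d{dt}\sum_n\varpi_n|u_n|^2\le\sum_n\big(\dot\varpi_n+|\varpi_{n+1}-\varpi_n|+|\varpi_{n-1}-\varpi_n|\big)|u_n|^2 .
\end{equation}
In particular, the bound
\begin{equation}\label{star}
\big\|\min(e^{c\dep},\varepsilon^{-1})\,z\big\|\le C
\end{equation}
persists for a time $T+2$, with a larger constant.

{\bf Step 1. Decomposition of the outer field.}
Suppose that \eqref{star} holds up to time $kT$. Split $|z|^{2p}z$ at the depth where $e^{c\dep}=\varepsilon^{-1}$. The deep part has norm at most $(C\varepsilon)^{2p+1}\le\varepsilon^4$. On the shallow part, $|z_n|\le\min(1/2,Ce^{-c\dep(n)})$. So its norm $\|\cdot\|_\sharp$ is $o(1)$, and so is its Lipschitz constant from $\ell^2$ to $\|\cdot\|_\sharp$.

By Lemma \ref{tame}(2), we may include the shallow part in the output $g^m$ of $[mT,(m+1)T]$. This changes $g^m$ by $o(1)$. Let $\mathsf c^m$ be the signal attached to $g^m$ by Lemma \ref{interp}. Then \eqref{outer} gives
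\[
z(kT)=U^k\big(z(0)+[d^{(k)}]\big)+O(k\varepsilon^4),\qquad
d^{(k)}_l=g^l(0)1_{0\le l<k}+\sum_{0\le m<k}\mathsf c^m_{l-m}.
\]
We shall choose two signals $P^{\rm I},P^{\rm II}$, bounded by $1$, with disjoint supports in $l\ge0$. Define
\[
z^{\rm old}=z(0)-\mathfrak r+[d^{(k)}1_{<0}],\qquad f_l=d^{(k)}_l-P^{\rm I}_l-P^{\rm II}_l\quad(0\le l<k).
\]
Then
\begin{equation}\label{dec}
\begin{aligned}
z(kT)={}&U^k\mathfrak r+U^k\big(z^{\rm old}+[P^{\rm I}1_{<k}]\big)+U^k[P^{\rm II}1_{<k}]\\
&+U^k[f1_{[0,k)}]+U^k[d^{(k)}1_{\ge k}]+O(k\varepsilon^4).
\end{aligned}
\end{equation}
By the decay of $\mathsf c^m$, the vectors $[d^{(k)}1_{<0}]$ and $U^k[d^{(k)}1_{\ge k}]$ are tame and have norm $O(1/W)$. In particular $z^{\rm old}$ is within $\varepsilon^2$ of a tame vector.

{\bf Step 2. The choices.}
We construct leaves at the times $kT$, $0\le k\le k_*=\lceil\log^C(1/\varepsilon)\rceil$, each coming from an arc of the previous one. At time $jT$ we compute $d^{(j)}$, $z^{\rm old}$ and $f$ for the midpoint of the current leaf, and regard them as estimates.

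Compare these estimates with the values at any time $k\ge j$, for any point of the $k$-th leaf. By \eqref{past}, the outputs $g^m$ with $m<j$ differ by at most $e^{-(j-m)}$. Together with the decay of $\mathsf c^m$, this shows that the error in $d_l$ is at most $Ce^{-c\sqrt{j-l}}$ for $l<j$. These constants do not depend on $W$. Similarly, the error in $z^{\rm old}$ is at most $Ce^{-c\sqrt j}$. So we have the information that Propositions \ref{absorb} and \ref{game} require. We make the following choices.
\begin{itemize}
\item $P^{\rm I}$ absorbs $z^{\rm old}$, by Proposition \ref{absorb}(1) with accuracy $\varepsilon^2$.
\item $P^{\rm II}$ is the signal of Proposition \ref{absorb}(2) for the vector
\[
z_*=r_1\delta_{x+3}+\sqrt{r^2-2r_1^2}\,\delta_{x-3},
\]
translated so that it ends at $k_*$. We take $k_*$ so large that $P^{\rm II}$ starts after $P^{\rm I}$ has ended.
\item $\ell_j$ is given by the strategy of Proposition \ref{game}, and the next leaf is given by Lemma \ref{park} with $\ell=\ell_j$.
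\end{itemize}

{\bf Step 3. The construction can be continued.}
We show by induction on $k$ that \eqref{range} and \eqref{star} hold on the $k$-th leaf. Assume this for the earlier leaves, so that Step 1 applies. By Lemma \ref{park} and the choice of $\eta$,
\[
\re\langle\ell_l,f_l\rangle\le-4+o(1)+1+1\le-1,\qquad|f_l|\le2B_0+2\qquad(l<k).
\]
So the rules \eqref{rule} have been obeyed. By Proposition \ref{game}, the fourth term of \eqref{dec} is tame and has norm at most $C(\log W)^C/W$.

Lemma \ref{tame}(1) and Proposition \ref{absorb} now give $\|z(kT)\|_{>y}\le Ce^{-2cy}+C\varepsilon$, which implies \eqref{star}. The constants obtained here do not depend on those assumed at earlier times, because the latter entered only through terms that are $o(1)$.

Up to errors that are small with $\kappa_2$, $1/W$ and $\varepsilon$, we have the following. While $P^{\rm I}$ acts, \eqref{mono} shows that $\|\Pi_\pm z\|$ do not exceed their initial values. By \eqref{budget}, $|h_1|$ and $|h_2|$ do not fall below theirs. While $P^{\rm II}$ acts, $\|\Pi_{\sigma_1}z\|^2\le r^2-r_1^2$ and $\Pi_{\sigma_2}z=0$. So $|h_1|\ge r_1$ and $|h_2|=r$. This proves \eqref{range}. On the last leaf, up to the same errors,
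\[
|u_{x-1}|=|u_{x+3}|=r_1,\qquad|u_{x+2}|=r .
\]

{\bf Step 4. The step.}
Apply Lemma \ref{step} to the last leaf, and let $t_*\le2$ be the time it takes. Condition (Hi) is conserved. Condition (Hii) at $x+1$ follows from Lemma \ref{step} and \eqref{budget}. The bound \eqref{packet} follows from \eqref{star}.

It remains to verify (Hiii). Let $\mathfrak r_1$ be the second term of \eqref{dec} at $k=k_*$, evaluated at the midpoint of the leaf. Then $\|\mathfrak r_1\|\le C_1\varepsilon^2$, and this term varies along the leaf by at most $Ce^{-c\sqrt{k_*}}\le\varepsilon^4$. Hence
\[
z(k_*T)=U^{k_*}\mathfrak r+\mathfrak r_1+z'+O(k_*\varepsilon^4),
\]
where $z'$ is the sum of the third, fourth and fifth terms of \eqref{dec}. The vector $z'$ is tame, with a constant that \emph{does not depend on $M$}.

The restriction of $u(k_*T)$ to $\Lambda_{x+1}$ is $\mathcal Sz(k_*T)+h_1\delta_{x-1}$. During the step it solves \eqref{outer} with $K_{x+1}$ and bounded boundary terms. Split the nonlinearity as in Step 1. By Lemma \ref{tame}(2),(3), the final outer field is
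\[
e^{it_*K_{x+1}}\mathcal S(U^{k_*}\mathfrak r+\mathfrak r_1)+z''+O(k_*\varepsilon^4),
\]
where $z''$ is tame with a constant independent of $M$. We define $M$ to be this constant. The first term is the new $\mathfrak r$, and its norm is at most $\|\mathfrak r\|+C_1\varepsilon_x^2$. The error is at most $\varepsilon_{x+1}^2$ if $x_0$ is large. \hfill$\square$

\begin{proof}[Proof of Theorem \ref{main}]
The hypotheses are invariant under $n\mapsto-n$, so it suffices to construct a packet that escapes to $-\infty$.

For $N>x_0$, take the leaf at position $-N$ with $\xi^s=0$, $h=(r,r)$, $z=0$ and $J=J_*$. It is admissible with $\mathfrak r=0$. Theorem \ref{ind} gives a solution $u^N$ that passes through all the positions from $-N$ to $-x_0$. Translate time so that $t_{-x_0}=0$. Then
\[
|x|-x_0\le-t_x\le|x|\log^C|x|\qquad(-N\le x\le-x_0).
\]

Apply \eqref{flux} on $[t_x,0]$ with the weight $\varpi_n=(1+e^{4|x|+6(t-t_x)-|n|})^{-1}$. The right-hand side of \eqref{flux} is nonpositive. By \eqref{packet}, the weighted mass at time $t_x$ is at most $C\varepsilon_x^2$. For large $|x|\le N$ we obtain
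\[
\|u^N(0)1_{|n|>x^2}\|\le C\varepsilon_x .
\]
So along a subsequence $u^N(0)$ converges in $\ell^2$, and the limit has the decay claimed in the theorem. Passing to a further subsequence, each time $t_x$ converges as well.

The flow of \eqref{NLS} is continuous on $\ell^2$. So the limiting solution $u^\infty$ satisfies \eqref{packet} on $[t_x,t_{x+1}]$ for every $x<-x_0$. Put $u(t)=\overline{u^\infty(-t)}$, and let $X(t)=|x+1|$ when $-t\in(t_x,t_{x+1}]$. Then $t\le|x|\log^C|x|$, which gives the lower bound on $X(t)$ and $\varepsilon_x\le Ce^{-c\log^2(2+t)}$. The bound on $\|u\|$ follows from (Hi).
\end{proof}

\appendix

\section{The frozen system}\label{appA}

We prove Proposition \ref{fast}. Two standard theorems are used.
\begin{itemize}
\item \emph{Fenichel's theorem} \cite{Fen}. In a smooth family of vector fields, a compact normally hyperbolic manifold of equilibria persists as an invariant manifold. This manifold, and compact parts of its stable and unstable manifolds, depend $C^3$-smoothly on the parameters. The exponential rates of approach are uniform.
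\item \emph{The Birkhoff--Smale theorem} \cite{KH}. Let $\Gamma$ be a transverse homoclinic orbit to a hyperbolic periodic orbit $\gamma$. For each large $N$, a fixed small neighbourhood of $\gamma\cup\Gamma$ contains exactly one periodic orbit that runs once along $\Gamma$ and $N$ times around $\gamma$. It is hyperbolic and is transversely connected to $\gamma$ in both directions. This is uniform over compact families.
\end{itemize}

In this appendix $r=\nu^2$, and $o(1)$ refers to $\nu\to0$. Write
\[
h=r\mathsf h,\qquad\mathsf h_+=\mathsf h_1+\mathsf h_2,\qquad E=2+r(a+|\mathsf h_+|^2/a),
\]
with $|\mathsf h_j|\le1.1$ and $|a-2.5|\le0.1$. The parameters in part (4) are $\mathsf h=(0,1)$, $a=2.5$. Put $\psi=\phi_1-\phi_2$ and
\[
G(\phi)=a\,|1-\bar{\mathsf h}_+e^{i\phi}/a|^2\ge c>0 .
\]
On the energy level, $S=e_1+e_2$ is a function of the angles, and
\[
S=4\sin^2\tfrac\psi2+rG(\phi_1)+O\big(r|\sin\tfrac\psi2|\big),\qquad y_j'=\partial_{\phi_j}S .
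\]
Let $\mu=2\sqrt{e_1e_2}/r$ and $D=\log(G(\phi_1)/\mu)$. Then
\begin{equation}\label{D}
\psi'^2=S^2-r^2\mu^2,\qquad
D'=\frac r2G_\phi(\phi_1)\Big(\frac{2e_1}{rG(\phi_1)}-1\Big)+O\big(r|\sin\tfrac\psi2|\big).
\end{equation}

\subsection{The periodic orbit and its homoclinic orbits}
In the variables $\Psi=\psi/\nu$, $P=(e_1-e_2)/r$ and the time $\sigma=\nu\tau$, the system is smooth in $\nu$ and reads
\[
\Psi_\sigma=P,\qquad P_\sigma=2(\Psi^2+G)\Psi+O(\nu),\qquad(\phi_1)_\sigma=\tfrac\nu2\big(\Psi^2+G+P+O(\nu)\big).
\]
At $\nu=0$ the circle $\Psi=P=0$ is normally hyperbolic. By Fenichel's theorem it continues to a hyperbolic periodic orbit $\gamma^0$, on which $\Psi,P=O(\nu)$. Its action is
\[
J=2\int_0^{2\pi}\log(rG/2)\,d\phi+o(1)=4\pi\log(ra/2)+o(1).
\]
Since $\partial_EJ>0$, the region of Proposition \ref{fast} lies within our parameter range if $\kappa_1$ is small.

At $\nu=0$ the separatrices are $P^2=\Psi^2(\Psi^2+2G)$, that is, $D=0$. Consider the branch of $W^u(\gamma^0)$ on which $\psi$ decreases. On it $D=O(\nu^2)$ at $\Psi=0$. By \eqref{D}, $D_\sigma=\nu\frac{G_\phi}{2G}(\Psi^2-|P|)+O(\nu^2)$. At $\Psi=-L$, this branch is therefore the graph
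\[
D=\nu\frac{G_\phi}{2G}\int_0^L\Big(\frac\Psi{\sqrt{\Psi^2+2G}}-1\Big)d\Psi+O_L(\nu^2)\quad\text{in }C^1(\phi_1).
\]
The integral is $-\sqrt{2G}+O(1/L)$.

For $L\nu\le|\psi|\le\pi$, use $\psi$ as time. There $|\psi'|\asymp\psi^2$ and $e_1=O(\nu^4/\psi^2)$. So
\[
d\phi_1/d\psi=O(\nu^4/\psi^4),\qquad d\log\mu/d\psi=O(\nu^2/\psi^2),
\]
and the same bounds hold for the derivatives in $(\phi_1,\mu)$. Hence this passage is the identity up to $O(\nu/L)$ in $C^1$.

The branch of $W^s(\gamma^0)$ arriving at $\psi=-2\pi$ is treated in the same way. Letting $L\to\infty$, we find on the section $\psi=-\pi$ the graphs
\begin{equation}\label{mel}
W^u:\ D=-\nu\Big(\frac{G_\phi}{\sqrt{2G}}+o(1)\Big),\qquad W^s:\ D=\nu\Big(\frac{G_\phi}{\sqrt{2G}}+o(1)\Big)\quad\text{in }C^1 .
\end{equation}
If $|\mathsf h_+|\ge1/2$, they cross transversely at a unique point near the maximum point $\phi_*$ of $G$, where $e^{i\phi_*}=-\mathsf h_+/|\mathsf h_+|$. Call this homoclinic orbit $\Gamma^1$. Exchanging the two sites gives $\Gamma^2$.

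Let $\gamma^l$ be the Birkhoff--Smale orbit near $\Gamma^l$ along which $\phi_l$ winds $N$ times. The large number $N$ is chosen after $\nu$. The frozen system is invariant under phase rotations and under $(\phi,\tau,h)\mapsto(-\phi,-\tau,\bar h)$. So uniqueness gives part (1).

\subsection{The averaged forces}
Let $f$ be a smooth function. Write $f^0(\phi_1)$ and $e_1^0(\phi_1)$ for the values of $f$ and $e_1$ on $\gamma^0$, and $\langle f\rangle$ for the mean of $f$ on $\gamma^0$. The function $(f^0-\langle f\rangle)e_1/e_1^0$ is the time derivative of a periodic function of $\phi_1$. Hence $\oint_{\gamma^1}(f-\langle f\rangle)d\tau$ tends, as $N\to\infty$, to
\[
I(f)=\int_{\Gamma^1}\Big[f-f^0(\phi_1)+\big(f^0(\phi_1)-\langle f\rangle\big)\Big(1-\frac{e_1}{e_1^0(\phi_1)}\Big)\Big]d\tau .
\]
The integrand vanishes on $\gamma^0$. Thus $\mathcal T^1(F^1_j-F^0_j)\to I_j:=I(e^{i\phi_j})$.

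Put $\sigma=0$ at $\psi=-\pi$. The factor $1-e_1/e_1^0$ is $O(e^{-c|\sigma|})$ and converges to $(|P|-\Psi^2)/G$. Also $F_1^0\to\mathsf h_+/a$, by the Poisson formula. Dominated convergence gives
\begin{equation}\label{I1}
\nu I_1\longrightarrow-\sqrt{8/G(\phi_*)}\,\Big(1+\frac{|\mathsf h_+|}a\Big)\frac{\mathsf h_+}{|\mathsf h_+|}.
\end{equation}
Suppose that $\arg(h_1/h_2)=\pm\pi/2$ and $|h_1|\le|h_2|$. Then \eqref{I1} gives $|\im(\bar I_1h_1)|\ge c|h_1|/\nu$. If $|h_2|\le|h_1|$, use $\Gamma^2$ and the second identity in \eqref{dJ}. This proves part (3).

Now let $h_1,h_2>0$. By reversibility, the $I_j$ are real and $\phi_1=\pi$ at $\sigma=0$. Take $f=e^{i\phi_1}-e^{i\phi_2}=e^{i\phi_1}(1-e^{-i\psi})$. Since $f^0=O(\nu^2)$, the second term of $I(f)$ is $O(\nu)$. In the first term we have $|f-f^0|\le C\nu|\sigma|^{-1}e^{-c|\sigma|}$ and $|\phi_1-\pi|\le C\nu|\sigma|$. So replacing the factor $e^{i\phi_1}$ by $-1$ costs $O(\nu)$.

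The region $|\sin\frac\psi2|\le L\nu$ contributes $O_L(\nu)$ to the real part of what remains. Outside this region, $|\psi'|=2(1-\cos\psi)(1+O(L^{-2}))$. Therefore
\[
I_1-I_2\longrightarrow-\int_0^{2\pi}\frac{1-\cos\psi}{2(1-\cos\psi)}\,d\psi=-\pi .
\]
For $\Gamma^2$ the limit is $+\pi$. By \eqref{I1}, $I_1+I_2<0$ for both orbits. So the two vectors $(I_1,I_2)$ are independent, which proves part (2).

\subsection{The escaping orbits}
Now $G=2.9-2\cos\phi$. Start on the curve $W^u$ of \eqref{mel}, at a point where $G_\phi<0$ and $G=G_0\in[2,4.5]$. There $D=D_0\ge c\nu$. We follow the orbit as long as $G(\phi_1)\ge0.95$ and $D\ge D_0/2$. On this stretch $G_\phi\le-c$, and we use the time $ds=\frac r2|G_\phi|d\tau$.

Completing the square gives $S/r\ge G-C\nu^2>\mu$. So $\psi'$ stays negative, and
\[
\frac{2e_1}r=\frac{\mu^2}{S/r+\sqrt{(S/r)^2-\mu^2}}\le(1+C\nu)\,G\,\big(1-\sqrt{1-e^{-2D}}\big).
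\]
By \eqref{D},
\[
D_s\ge\sqrt{1-e^{-2D}}-C\nu-C|\sin\tfrac\psi2|,\qquad-(\log G)_s\le(1+C\nu)\big(1-\sqrt{1-e^{-2D}}\big).
\]
Each turn of $\psi$ takes a time $s\ge c\nu$, since $|\psi'|\le S$. Where $|\sin\frac\psi2|\ge\nu$ we have $|\psi'|\ge c\sin^2\frac\psi2$. Hence
\[
\int_0^s|\sin\tfrac\psi2|\,ds\le C\nu\log(1/\nu)\,(\nu+s).
\]
For small $\nu$ these errors are absorbed by $D_0\ge c\nu$ and $\sqrt{1-e^{-2D}}\ge c\sqrt\nu$. We get
\[
D(s)\ge0.9D_0+0.99\int_0^s\sqrt{1-e^{-2D}},\qquad\text{hence}\qquad e^{D}\ge\cosh(0.99s).
\]
The total decrease of $\log G$ is thus at most
\[
(1+C\nu)\int_0^\infty(1-\tanh0.99s)\,ds<\log2.05 .
\]
So $G\ge G_0/2.05>0.97$, and neither stopping condition is ever met.

It follows that $e_1\to0$ exponentially and $\phi_1\to\varphi$, with $G_0/2.05\le G(\varphi)\le G_0$. In particular $\sin\varphi\le-1/4$. The limiting periodic orbits in $\{e_1=0\}$ are normally attracting: on them the mean of $y_1'$ is $2r\sin\varphi/m$, with $m$ as in Lemma \ref{step}. So $\varphi$ depends smoothly on the starting point. It is not constant, because $G(\varphi)\le2$ for $G_0=2$, whereas $G(\varphi)>2.1$ for $G_0=4.5$. Restricting to an interval on which its derivative is nonzero proves part (4). \hfill$\square$

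\section{Diophantine estimates}\label{appB}

We prove Corollary \ref{corQP}. The argument combines a complex shift of the phase, as in \cite{SS}, with resolvent bounds at complex energies, as in \cite{DT}. Assume that $\lambda\le1$ and that $\lambda W$ exceeds a large absolute constant.

{\bf Step 1. Determinants.}
For even $k$ and $E\in\C$, let $\mathcal D_k(\theta)$ be the determinant of $H-E$ on a fixed interval of length $k$. Then $\zeta^k\mathcal D_k$ is a polynomial of degree $2k$ in $\zeta=e^{2\pi i\theta}$.

One of the numbers $E\pm W$ has modulus at least $W$. Call the other one $E'$. Take $|\zeta|=1$ if $|E'|\ge2\lambda$, and $|\zeta|=e^2$ otherwise. In both cases the diagonal entries have moduli alternately at least $\lambda$ and at least $W/2$. Divide the rows and the columns by the square roots of these moduli. The diagonal becomes unitary, and the remainder has norm at most $1/2$. So $|\mathcal D_k|\ge(\lambda W/8)^{k/2}$ on this circle.

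Factoring the polynomial, we see that its Mahler measure $\mathcal M$ satisfies
\begin{equation}\label{mahler}
\mathcal M=\exp\int_0^1\log|\mathcal D_k|\,d\theta\ge(c\lambda W)^{k/2},\qquad
|\mathcal D_k(\theta)|\ge\mathcal M\prod_{i=1}^{2k}c\,\|\theta-\theta_i\|_{\R/\Z}.
\end{equation}
Here $2\pi\theta_i$ are the arguments of the roots, and $c$ is absolute.

{\bf Step 2. A good interval.}
Let $\alpha$ be Diophantine, that is, $\|n\alpha\|_{\R/\Z}\ge c_\alpha|n|^{-\tau}$ for some $c_\alpha,\tau>0$ and all $n\ne0$. Consider the points $\theta+2j\alpha$, $0\le j<3k$. For each $i$ discard the point nearest to $\theta_i$. At least $k$ points remain, and they are at distance at least $c_\alpha'k^{-\tau}$ from every $\theta_i$.

The discrepancy of the $3k$ points is $O(k^{-c})$ for some $c=c(\alpha)>0$. Apply Koksma's inequality \cite{KN} to $-\log\max(\|\cdot-\theta_i\|_{\R/\Z},c'_\alpha k^{-\tau})$. For $k\ge k_0(\alpha)$, the sum of this function over the points is at most $7k$. Sum over $i$ and average over the remaining points. By \eqref{mahler}, one of them has $|\mathcal D_k|\ge(c\lambda W)^{k/2}\ge e^k$, with a new absolute constant $c$.

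Thus, if $m-n$ is large, there are $n\le a<b\le m$ with $|\det(H|_{(a,b)}-E)|\ge e^{(m-n)/8}$.

{\bf Step 3. The propagator.}
Let $\mathcal R=(H-E)^{-1}$, where $E$ has distance $\epsilon\le1$ from $[-W-3,W+3]$. By the Schur complement formula, the inverse of the $2\times2$ block of $\mathcal R$ on $\{a,b\}$ has off-diagonal entries $\pm1/\det(H|_{(a,b)}-E)$. Hence $|\mathcal R(a,b)|\le\epsilon^{-2}e^{-(m-n)/8}$.

The resolvent identity on the two half-lines outside $[a,b]$ gives $|\mathcal R(n,m)|\le\epsilon^{-2}|\mathcal R(a,b)|$. Integrating over the contour with $\epsilon=1/(1+|t|)$, we obtain
\[
|e^{itH}(n,m)|\le C_\alpha W(1+|t|)^4e^{-|n-m|/8}.
\]
This is \eqref{UL} with $A=8$ once $W$ is large. The bound on the moments now follows from Theorem \ref{main}.

{\bf Step 4. Point spectrum.}
We use \cite[Theorem 1.1]{HS}. It concerns analytic quasi-periodic block Jacobi operators with invertible off-diagonal blocks and Diophantine frequencies. It states that, if all Lyapunov exponents are bounded away from zero uniformly in the energy and the frequency, then at a fixed phase Anderson localization holds for almost every frequency.

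Take the off-diagonal block $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and the diagonal block $\operatorname{diag}(W,-W)+\lambda\cos2\pi(\theta+n\alpha)$. This operator is the direct sum of $H$ and its analogue with $-W$ in place of $W$. Since $\mathcal D_k$ is an entry of the transfer matrix, \eqref{mahler} shows that both summands have Lyapunov exponent at least $\frac12\log(c\lambda W)>0$. So the theorem applies. \hfill$\square$

\end{document}
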